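\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand\lra{\longrightarrow}
\newcommand\MU{\mathrm{MU}}
\newcommand\BP{\mathrm{BP}}
\newcommand\K{\mathrm{K}}
\newcommand\E{\mathrm{E}}
\newcommand\T{\mathrm{T}}
\newcommand\HH{\mathrm{H}}
\newcommand\Ind{\mathrm{Ind}}
\newcommand\Th{\mathrm{Th}}
\newcommand\Br{\mathrm{Br}}
\newcommand\Tor{\mathrm{Tor}}
\newcommand\Bog{\tilde{B}_0}

\title[Mumford--Morita--Miller classes and the Bogomolov multiplier]
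{Mumford--Morita--Miller classes\\and the Bogomolov multiplier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine what the Mumford--Morita--Miller classes in complex cobordism
remember about an action of a finite group on a surface. Besides fixed-point
data they see an invariant in the Bogomolov multiplier, which is invisible to
$K$-theory but is detected at every chromatic height $n\geq 2$. As by-products we
find finite groups with complex cobordism in odd degree, and $2$-groups with
Morava $K$-theory in odd degree.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Premise}

Let $\rho$ be a faithful orientation-preserving action of a finite group $G$ on a
closed connected oriented surface $\Sigma$. Its Borel construction is a surface
bundle $\pi:\Sigma_{hG}\to BG$, so each complex-oriented cohomology theory $\E$
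provides classes
$$\kappa_i^E(\rho):=\pi_!^E\big(c_1^E(T_\pi)^{i+1}\big)\in\E^{2i}(BG),\qquad i\geq -1.$$
These were introduced by Randal-Williams \cite{RW}. He proves a localisation
theorem for $\pi_!^{MU}$ in degrees $\geq 2$ \cite[Theorem 4.1]{RW} and, extending
work of Kawazumi--Uemura \cite{KU}, expresses the classes with $i\geq0$ in terms
of fixed-point data. The class $\kappa^{MU}_{-1}$, which determines all the others,
is treated only for cyclic groups. There it is given by a formula, and it is a
complete conjugacy invariant if the order is a prime power
\cite[Corollaries 4.5 and 4.3]{RW}. Whether it can be described by fixed-point
data for a general $G$ is left open.

We shall see that it cannot, and that the failure is measured exactly by the
\emph{Bogomolov multiplier} $\Bog(G)$, the quotient of $\HH_2(G;\bZ)$ by the
classes of tori. Two actions with the same fixed-point data may be glued along
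neighbourhoods of their non-free orbits to give a free action, and so have a
difference class $\delta(\rho,\rho')\in\Bog(G)$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $\rho$ and $\rho'$ be faithful actions of a finite $p$-group $G$ on $\Sigma$,
and let $\E$ be a Morava $E$-theory at $p$ of height $n\geq2$, with any complex
orientation. The following are equivalent:
\begin{enumerate}[(i)]
\item $\kappa_{-1}^{MU}(\rho)=\kappa_{-1}^{MU}(\rho')$,
\item $\kappa_{i}^{MU}(\rho)=\kappa_{i}^{MU}(\rho')$ for all $i\geq-1$,
\item $\kappa_{i}^{E}(\rho)=\kappa_{i}^{E}(\rho')$ for all $i\geq-1$,
\item $\rho$ and $\rho'$ have the same fixed-point data, and $\delta(\rho,\rho')=0$,
\item $\rho$ and $\rho'$ are equal in the unitary equivariant bordism group
$\Omega_2^{U,G}$.
\end{enumerate}
In contrast, $\kappa_i^K(\rho)=\kappa_i^K(\rho')$ for all $i\geq-1$ if and only if
$\rho$ and $\rho'$ have the same fixed-point data.

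For an arbitrary finite group $G$, each of (i) and (ii) holds if and only if (iv)
holds on every Sylow subgroup.
\end{thm}

The next theorem shows that every value of $\delta$ occurs, so the bound $n\geq2$
is optimal. It also computes $\kappa_{-1}^{MU}$ for all finite groups, up to the
torsion that fixed-point data cannot account for. Write $S\subset\Sigma$ for the
set of points with nontrivial stabiliser, and for $q\in S$ put $m_q=|G_q|$ and
$x_q=c_1^{MU}(T_q\Sigma)\in\MU^2(BG_q)$. Let
$$\emptyset_m(x):=\frac{[m](x)}{x},\qquad
\lambda_m(x):=\frac{m-\emptyset_m(x)}{x}\qquad\text{in }\MU^*[[x]].$$

\begin{thm}\label{thm:formula}
Let $\rho$ be a faithful action of a finite group $G$ on a surface $\Sigma$ of
genus $g$, with quotient of genus $h$. The image $\mathcal{B}$ of the norm map
$\HH_2(G;\bZ)\to\MU^{-2}(BG)$ is isomorphic to $\Bog(G)$, and the following hold.
\begin{enumerate}[(i)]
\item In $\MU^{-2}(BG)[1/|G|]$ the class $\kappa_{-1}^{MU}(\rho)$ is equal to
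$$\Big(1-h-\sum_{[q]\in S/G}\big(1-\tfrac1{m_q}\big)\Big)[\bP^1]\cdot\Ind_{\{e\}}^G(1)
+\sum_{[q]\in S/G}\tfrac1{m_q}\Ind_{G_q}^G\big(\lambda_{m_q}(x_q)\big).$$
After multiplying by $|G|$, this identity holds in $\MU^{-2}(BG)/\mathcal{B}$.
\item On the actions of genus $g+k|G|$ having the fixed-point data of $\rho$, the
values of $\kappa_{-1}^{MU}$ lie in one coset of $\mathcal{B}$. For all large $k$
they fill that coset.
\end{enumerate}
In particular $\kappa_{-1}^{MU}$ is a function of the genus and the fixed-point
data if and only if $\Bog(G)=0$.
\end{thm}

Both results rest on Theorem \ref{thm:norm}, which computes the kernel of the norm
map on $\HH_2(G;\bZ)$. The idea is that a resolution of the quotient $V/G$ of a
faithful representation is a \emph{finite} complex on which the Bogomolov
multiplier can be seen, while $K(n)$-locally every map from $BG$ to a finite
complex factors through the norm. Along the way we extend the localisation theorem
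to all degrees (Theorem \ref{thm:loc}). In Section \ref{sec:odd} we deduce that the
Morava $K$-theory and the complex cobordism of $BG$ can have odd-degree classes;
the latter disproves a conjecture of Kono--Yagita \cite{KY}.

\vspace{1ex}
\noindent\textbf{Earlier work.} Samperton \cite{Samperton} discovered that the
Bogomolov multiplier obstructs a free action on a surface from bounding, and
Angel--Samperton--Segovia--Uribe \cite{ASSU} computed $\Omega_2^{U,G}$. The
equivalence of (iv) and (v) in Theorem \ref{thm:main} is essentially theirs.
Abouzaid--Bai \cite{AB} use resolutions of quotient singularities in bordism
theory, and prove that $\Omega_*^{U,G}$ injects into homotopical equivariant
bordism. These works do not address whether the torsion classes survive to the
Borel theory $\MU^*(BG)$, where the Mumford--Morita--Miller classes live, nor the
height at which they appear. That is what is new here.

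\section{Recollections and conventions}

Throughout, $G$ is a finite group, $Y_{hG}=EG\times_GY$, and homology has integer
coefficients unless others are shown. Actions on surfaces preserve orientation.

\subsection{Surfaces and their classes}\label{sec:surfaces}

It will be convenient to allow disconnected surfaces. A \emph{$G$-surface} is a
closed oriented surface with a $G$-action in which each stabiliser acts faithfully
on the tangent plane; for a connected surface this says that the action is
faithful. Its tangent bundle has an invariant complex structure, unique up to
homotopy. Its \emph{fixed-point data} is the isomorphism class of the finite
$G$-set $S$ together with the equivariant complex line bundle $T\Sigma|_S$. We
write $\Ind_H^G$ for the transfer along $BH\to BG$.

We take the following from \cite[Sections 2 and 4]{RW}. If $x$ is the first Chern
class of a faithful character of $C_m$, then $\MU^*(BC_m)=\MU^*[[x]]/([m](x))$ and
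\begin{equation}\label{eq:ann}
\mathrm{Ann}(x)=\MU^*\cdot\emptyset_m(x),\qquad \emptyset_m(x)=\Ind_{\{e\}}^{C_m}(1).
\end{equation}
The constant term of $\lambda_m(x)$ is $\binom m2[\bP^1]$. The ring $\MU^*(BG)$ is
complete and Hausdorff for the skeletal filtration. The Landweber--Novikov
operations satisfy $s_{i+1}(\kappa_{-1}^{MU})=(-1)^{i+1}\kappa_i^{MU}$. Finally,
for $j\geq1$,
\begin{equation}\label{eq:kappaj}
\kappa_j^{MU}(\rho)=\sum_{[q]\in S/G}\Ind_{G_q}^G(x_q^j),
\end{equation}
and $\kappa_0^{MU}(\rho)$ is determined by the genus and the fixed-point data.

\subsection{Equivariant bordism and the norm}

Let $\Omega_j^{U,G}$ be the bordism group of closed $G$-manifolds $M^j$ with an
invariant complex structure on $TM\oplus\bR^k$, where $G$ acts trivially on
$\bR^k$. Sending $M$ to $\pi_!^{MU}(1)$, for $\pi:M_{hG}\to BG$, defines a
homomorphism $\Omega_j^{U,G}\to\MU^{-j}(BG)$ which commutes with restriction and
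induction \cite{tomDieck}. On $G$-surfaces it is $\kappa_{-1}^{MU}$. Principal
$G$-bundles give a homomorphism $\iota:\MU_j(BG)\to\Omega_j^{U,G}$.

A spectrum $\T$ with $G$-action has a natural norm map $\T_{hG}\to\T^{hG}$
\cite{GM}. For the trivial action this gives
$$N:\T_j(BG)\lra\T^{-j}(BG).$$
For $\T=\MU$ it is the composition of the two homomorphisms above:
\begin{equation}\label{eq:norm}
N[M/G\to BG]=\pi_!^{MU}(1)\quad\text{if $G$ acts freely on $M$.}
\end{equation}
Indeed, the norm of $\Th(-TM)$ carries the Pontrjagin--Thom collapse of $M/G$ to
the equivariant collapse of $M$, and one then applies the Thom class. We use the
following theorem of Greenlees--Sadofsky and Hovey--Sadofsky; see \cite{CM} for
this formulation.

\begin{thm}[\cite{GS,HS}]\label{thm:tate}
If $\T$ is $K(n)$-local then the norm map $\T\wedge BG_+\to F(BG_+,\T)$ is a
$K(n)$-equivalence.\qed
\end{thm}

For a connected space $X$ the Atiyah--Hirzebruch spectral sequence gives
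$\MU_2(X)=\bZ\{[\bP^1]\}\oplus\HH_2(X)$. We always identify $\HH_2(X)$ with the
reduced group $\widetilde{\MU}_2(X)$.

\subsection{The Bogomolov multiplier}

A pair of commuting elements of $G$ gives a map $S^1\times S^1\to BG$. Call an
element of $\HH_2(G)$ \emph{toral} if it lies in the subgroup generated by the
classes of such maps, and let $\Bog(G)$ be the quotient by this subgroup. The
second homology of an abelian group is toral. Hence the Pontrjagin dual of
$\Bog(G)$ is the group $B_0(G)\subset\HH^2(G;\bQ/\bZ)$ of classes vanishing on all
abelian subgroups.

\begin{thm}[Bogomolov \cite{Bogomolov}; see also \cite{CTS}]\label{thm:bog}
Let $V$ be a faithful complex representation of $G$, and $X$ be a smooth
projective variety with function field $\bC(V)^G$. The map
$\HH^2(G;\bQ/\bZ)\to\Br(\bC(X))$ given by the Galois extension $\bC(V)/\bC(X)$
identifies $B_0(G)$ with the subgroup $\Br(X)$.\qed
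\end{thm}

The next lemma is known (see \cite{ASSU}), and we include its short proof.

\begin{lem}\label{lem:toral}
If $\alpha\in\HH_2(G)$ is toral then $\iota(\alpha)=0$, and so $N(\alpha)=0$.
\end{lem}
\begin{proof}
As $\iota$ commutes with induction, we may suppose that $\alpha$ is the class of a
surjection $\bZ^2\to G$. The associated cover of the torus is a Lie group
$S^1\times S^1$, on which $G$ acts by translations. This action extends to
$D^2\times S^1$, which has an invariant stable complex structure. Its boundary
therefore gives a class $c[\bP^1]+\alpha$ in the kernel of $\iota$. Forgetting the
action kills the torsion class $\iota(\alpha)$, as $\MU_2=\bZ$, and shows that
$c|G|=0$.
\end{proof}

\section{The norm of $\HH_2(G)$}

\begin{thm}\label{thm:norm}
The norm induces an injection $\Bog(G)\to\MU^{-2}(BG)$. For a Morava $E$-theory
$\E$ at $p$ of height $n\geq2$ it induces an injection
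$\Bog(G)_{(p)}\to\E^{-2}(BG)$. The map $\Bog(G)\to\K^{-2}(BG)$ is zero.
\end{thm}

The proof has three steps, which occupy the next three subsections.

\subsection{Maps to finite complexes}

A map of spectra $\phi:\Sigma^\infty BG_+\to\MU\wedge X_+$ extends, for each
$\MU$-module spectrum $\T$, to a map $\phi_T:\T\wedge BG_+\to\T\wedge X_+$. We
write $\phi_*$ for the induced map on homotopy groups.

\begin{lem}\label{lem:factor}
Suppose that $X$ is a finite complex, and that $u:\MU\to\T$ is a map of
$\MU$-module spectra with $\T$ being $K(n)$-local. If $a\in\MU_j(BG)$ has
$u_*\phi_*(a)\neq0\in\T_j(X)$, then $u_*N(a)\neq0\in\T^{-j}(BG)$.
\end{lem}
\begin{proof}
As $X$ is finite, $\T\wedge X_+$ is $K(n)$-local. By Theorem \ref{thm:tate} the
map $\phi_T$ therefore factors through the norm. Now use that both $\phi_*$ and
$N$ commute with $u_*$.
\end{proof}

\subsection{Resolving $V/G$}

\begin{prop}\label{prop:finite}
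There are a connected finite complex $X$ and a map
$\phi:\Sigma^\infty BG_+\to\MU\wedge X_+$ such that $\phi_*$ sends each non-toral
class $\alpha\in\HH_2(G)$ to a nonzero element of $\HH_2(X)\subset\MU_2(X)$.
\end{prop}
\begin{proof}
Take $V$ and $X$ as in Theorem \ref{thm:bog}, with $d=\dim_\bC V$. There is a
$G$-invariant rational map $\bP(V\oplus\bC)\dashrightarrow X$. Let $Y$ be a
$G$-equivariant resolution of singularities \cite{BM} of the closure of its graph.
Thus $Y$ is a smooth projective $G$-variety with morphisms
$$\bP(V\oplus\bC)\overset{b}{\longleftarrow}Y\overset{f}{\lra}X,$$
where $b$ is equivariant and birational and $f$ is invariant. Over every small
enough dense Zariski open $U\subset X$, the map $f$ is a principal $G$-bundle. Put
$Z:=Y_{hG}$, and write $\pi:Z\to BG$ and $f:Z\to X$ for the induced maps.

Let $\eta:=b^*c_1^{MU}(\mathcal{O}(1))^d\in\MU^{2d}(Z)$, and let $u_{-T_\pi}$ be
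the Thom class. Using the fibrewise collapse map and the Thom diagonal, form
$$\psi:\Sigma^\infty BG_+\lra\Th(-T_\pi)\lra\Th(-T_\pi)\wedge Z_+
\xrightarrow{\ \eta u_{-T_\pi}\wedge 1\ }\MU\wedge Z_+,$$
and let $\phi$ be its composition with $f$. On homology we have
$\psi_*(a)=\eta\frown\pi^!(a)$, so $\pi_*\psi_*(a)=\pi_!(\eta)\frown a$. In ordinary
cohomology $\pi_!(\eta)\in\HH^0(BG)$ is the degree of $b$, which is $1$.

The group $\HH_2(G)$ is finite. Hence for $\alpha\in\HH_2(G)$ the class
$z:=\psi_*(\alpha)$ is torsion, so lies in $\HH_2(Z)$, and it satisfies
$$\pi_*(z)=\alpha,\qquad f_*(z)=\phi_*(\alpha).$$
If $\alpha$ is not toral, choose $\xi\in B_0(G)$ with $\xi(\alpha)\neq0$.

By the Kummer sequence and the comparison of \'etale with singular cohomology, the
map $\HH^2(X;\bQ/\bZ)\to\Br(X)$ is onto, and
$\Br(\bC(X))=\mathrm{colim}_U\,\HH^2(U;\bQ/\bZ)$. So Theorem \ref{thm:bog} provides
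a class $\xi'\in\HH^2(X;\bQ/\bZ)$, and a $U$ as above, such that $\pi^*\xi-f^*\xi'$
vanishes on $(f^{-1}U)_{hG}\simeq U$. This difference therefore lifts to
$$\HH^2\big(Z,(f^{-1}U)_{hG};\bQ/\bZ\big).$$
The groups $\HH^j(Y,f^{-1}U;\bQ/\bZ)$ vanish for $j<2$. For $j=2$ we have one copy
of $\bQ/\bZ$ for each irreducible divisor in $Y-f^{-1}U$, and $G$ permutes these
copies. By the Serre spectral sequence the displayed group is the group of
invariants, which is a sum of copies of $\bQ/\bZ$ and so is divisible. Its
elements therefore vanish on the torsion class $z$, giving
$$\xi'(\phi_*\alpha)=(f^*\xi')(z)=(\pi^*\xi)(z)=\xi(\alpha)\neq0.\qedhere$$
\end{proof}

\subsection{Two-dimensional classes at height two}

We have no useful bound on the dimension of $X$, so need a detection result which
is independent of it. Put $v_1=[\bP^{p-1}]$. For classes that are nonzero mod $p$,
the first assertion below follows from Ravenel and Wilson's solution of the
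Conner--Floyd conjecture \cite{RavWil} (see \cite{JW} for $p=2$). We give an
argument which covers all classes and all primes.

\begin{prop}\label{prop:height2}
Let $X$ be a connected finite complex, and $a\in\HH_2(X)\subset\MU_2(X)$ be a
nonzero element of $p$-power order. Then the annihilator of $a$ in $\MU_*$ is
contained in $(p,v_1)$. If $\E$ is a Morava $E$-theory at $p$ of height $n\geq2$,
then the image of $a$ in $\pi_2(\E\wedge X_+)$ is nonzero.
\end{prop}
\begin{proof}
We work with modules over $R:=\MU_{(p)}$ in the sense of \cite{EKMM}. Let
$\ell:=\BP\langle1\rangle$ be the quotient of $R$ with
$\pi_*\ell=\bZ_{(p)}[v_1]$, and let $Q:=K(\bZ/p^\infty,2)$. We need two facts.
\begin{enumerate}[(a)]
\item The reduced complex $K$-homology of $Q$ vanishes \cite{AH}. As $v_1^{-1}R$ has
the Bousfield class of $p$-local $K$-theory \cite{Ravenel}, the reduced cohomology
of $Q$ with coefficients in any $v_1^{-1}R$-module vanishes. The same holds for
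coefficients in any rational spectrum.
\item By Wilson's splitting theorem \cite{Wilson}, the map
$\BP^j(-)\to\BP\langle1\rangle^j(-)$ is onto on spaces for $j\leq 2p+2$. Hence so
is $R^j(-)\to\ell^j(-)$.
\end{enumerate}
For an $R$-module $M$ define $M/p^\infty$ and $M'$ by the cofibre sequences
$$M\lra M[1/p]\lra M/p^\infty,\qquad M/p^\infty\lra v_1^{-1}M/p^\infty\lra M'.$$
By (a), the two connecting maps give an isomorphism
$[\Sigma^\infty Q,\Sigma^jM']\cong[\Sigma^\infty Q,\Sigma^{j+2}M]$, which is
natural in $M$. By (b), it follows that every map
$\Sigma^\infty Q\to\Sigma^{2p}\ell'$ lifts to $\Sigma^{2p}R'$.

Now $\pi_*\ell'=\bZ/p^\infty\{v_1^{-1},v_1^{-2},\ldots\}$ has highest nonzero group
$\bZ/p^\infty$, in degree $2-2p$. The fundamental class of $Q$ thus gives a map
$$\Sigma^\infty Q\lra\Sigma^2\HH\bZ/p^\infty\lra\Sigma^{2p}\ell'$$
which is an isomorphism on $\pi_2$. A lift of it to $\Sigma^{2p}R'$ induces an
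$\MU_*$-linear map
$$\theta:\widetilde{\MU}_*(Q)\lra\pi_{*-2p}R',\qquad
\pi_*R'=R_*/(p^\infty,v_1^\infty),$$
which is injective on $\widetilde{\MU}_2(Q)=\pi_2(Q)$.

Choose a homomorphism $\HH_2(X)\to\bZ/p^\infty$ which is nonzero on $a$, and realise
it by a map $\xi:X\to Q$. Then $\theta\xi_*(a)\neq0$. The module
$R_*/(p^\infty,v_1^\infty)$ has an exhaustive increasing filtration whose quotients
are shifts of the domain $R_*/(p,v_1)$. So elements outside $(p,v_1)$ act
injectively on it, which proves the first assertion.

As $\widetilde{\MU}_*(X)$ vanishes in degrees $\leq0$, the class $a$ is primitive.
Thus $\MU_*/\mathrm{Ann}(a)\cong\MU_*\cdot a$ is an $\MU_*\MU$-subcomodule of
$\MU_*(X)$. The theory $\E$ is Landweber exact, so $\E_*\otimes_{\MU_*}-$ is exact
on such comodules \cite{Landweber}. We obtain an injection
$$\E_*/\mathrm{Ann}(a)\E_*\lra\E_*\otimes_{\MU_*}\MU_*(X)=\E_*(X),\qquad 1\longmapsto a.$$
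Its source surjects onto $\E_*/(p,v_1)$, which is nonzero as $n\geq2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:norm}]
The norm factors through $\Bog(G)$ by Lemma \ref{lem:toral}. Let
$\alpha\in\HH_2(G)$ be non-toral of $p$-power order. By Proposition
\ref{prop:finite} the class $\phi_*(\alpha)\in\HH_2(X)$ is nonzero, and by
Proposition \ref{prop:height2} it remains so in $\E$-homology. As $\E$ is
$K(n)$-local, Lemma \ref{lem:factor} shows that $N(\alpha)$ is nonzero in
$\E^{-2}(BG)$, and hence in $\MU^{-2}(BG)$. This proves the second statement.
Letting $p$ vary proves the first. The third holds because
$\K^0(BG)=R(G)^\wedge_I$ is torsion-free \cite{Atiyah}.
\end{proof}

\section{Finite group actions}

\subsection{Localisation in every degree}

For $i\geq2$ the following is \cite[Theorem 4.1]{RW}, and we adapt the proof given
there. The new term is a multiple of $\kappa_{-1}^{MU}$, so Theorem
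\ref{thm:formula} will complete the description of fibre integration.

\begin{thm}\label{thm:loc}
Let $\rho$ be a faithful action on a connected surface $\Sigma$, let
$y\in\MU^i(\Sigma_{hG})$ with $i\in\bZ$, and let $y_0\in\MU^i$ be its restriction to
a point.
\begin{enumerate}[(i)]
\item If $i$ is odd then $\pi_!^{MU}(y)=0$.
\item If $i$ is even then each $y|_q-y_0\in\MU^i(BG_q)$ is divisible by $x_q$, and
for any choice of quotients
$$\pi_!^{MU}(y)=y_0\cdot\kappa_{-1}^{MU}(\rho)+C\cdot\Ind_{\{e\}}^G(1)
+\sum_{[q]\in S/G}\Ind_{G_q}^G\Big(\frac{y|_q-y_0}{x_q}\Big),$$
where $C\in\MU^{i-2}$ is determined by restriction to a point.
\end{enumerate}
\end{thm}
\begin{proof}
Let $S^+$ be the union of $S$ and one free orbit. Then $U:=(\Sigma-S^+)/G$ is a
connected punctured surface, so $\MU^i(U)=\MU^i\oplus\HH^1(U;\MU^{i-1})$. The Thom
isomorphism gives an exact sequence
$$\bigoplus_{[q]\in S^+/G}\MU^{i-2}(BG_q)\xrightarrow{\ \sum j_{q!}\ }
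\MU^i(\Sigma_{hG})\lra\MU^i(U).$$

If $i$ is even then $y-y_0$ vanishes on $U$, so equals $\sum j_{q!}(z_q)$. Restricting
to $q$ gives $x_qz_q=y|_q-y_0$, and integrating gives
$$\pi_!^{MU}(y)=y_0\cdot\kappa_{-1}^{MU}(\rho)+\sum_{[q]\in S^+/G}\Ind_{G_q}^G(z_q).$$
The free orbit contributes an $\MU^*$-multiple of $\Ind_{\{e\}}^G(1)$, and by
\eqref{eq:ann} so does any change in the choice of quotients. Restriction to a
point determines $|G|\cdot C$, and hence $C$.

If $i$ is odd then the left-hand group vanishes, so $y$ is determined by
$y|_U\in\HH^1(U;\MU^{i-1})$. This class vanishes on a small loop around each
puncture, because the restriction to that loop factors through $\MU^i(BG_q)=0$. It
is therefore Poincar\'e dual to an $\MU^*$-linear combination of embedded circles
$\gamma\subset U$, and $y$ is the same combination of the classes $\gamma_!(1)$. By
\eqref{eq:norm} we have $\pi_!^{MU}\gamma_!(1)=N[\gamma\to BG]$. This is induced
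from $\MU^{-1}(BA)=0$ for a cyclic subgroup $A$, so it vanishes.
\end{proof}

\subsection{The difference class}

Let $\Sigma$ and $\Sigma'$ be $G$-surfaces with the same fixed-point data. Identify
invariant tubular neighbourhoods of $S$ and $S'$ with the disc bundle $\Delta$ of
$T\Sigma|_S\cong T\Sigma'|_{S'}$, and form the closed oriented surface
$$D:=(\Sigma-\mathrm{int}\,\Delta)\cup_{\partial\Delta}-(\Sigma'-\mathrm{int}\,\Delta).$$
The action on $D$ is free, so $D/G\to BG$ gives a class $d\in\HH_2(G)$.

\begin{lem}\label{lem:diff}
In $\Omega_2^{U,G}$ we have $[\Sigma]-[\Sigma']=\iota(c[\bP^1]+d)$, where $c$ is the
integer $(\chi(\Sigma)-\chi(\Sigma'))/2|G|$. Hence
$$\kappa_{-1}^{MU}(\Sigma)-\kappa_{-1}^{MU}(\Sigma')=c[\bP^1]\cdot\Ind_{\{e\}}^G(1)+N(d).$$
\end{lem}
\begin{proof}
Choose the complex structures on $T\Sigma$ and $T\Sigma'$ to agree over $\Delta$,
and smooth the corners of
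$$(\Sigma\times[0,1])\cup(\Delta\times[1,2])\cup(\Sigma'\times[2,3]).$$
The tangent bundle of this $G$-manifold is the sum of an equivariant complex line
bundle and a trivial real line. It is therefore a unitary bordism from $\Sigma$ to
$\Sigma'\sqcup D$, for some invariant stable complex structure on $D$. As $D$ is
free, its class is $\iota(c[\bP^1]+d)$ for some $c\in\bZ$. A Riemann surface is
bordant to $\frac12\chi\cdot[\bP^1]$, so forgetting the action determines $c$. The
last formula follows from \eqref{eq:norm}.
\end{proof}

We define $\delta(\Sigma,\Sigma')\in\Bog(G)$ to be the image of $d$. It is
independent of the choices made, by this lemma and Theorem \ref{thm:norm}. (It is a
relative form of the invariant used in \cite{Samperton}.)

\subsection{The class $\kappa_{-1}$}

\begin{proof}[Proof of Theorem \ref{thm:formula}]
The identification of $\mathcal{B}$ is Theorem \ref{thm:norm}.

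For (i) we compare $\Sigma$ with local models. Given $q\in S$ with $m=m_q$, let
$F_q\subset\bP(\bC^2\oplus T_q\Sigma)$ be the Fermat curve $z^m=u^m+v^m$, where $z$
is a coordinate on $T_q\Sigma$. The group $G_q$ fixes the $m$ points with $z=0$,
each having tangent representation $T_q\Sigma$, and acts freely elsewhere. Apply
Theorem \ref{thm:loc} (ii) to $F_q$ and $y=\pi^*(x_q)$, taking all quotients to be
$1$. This gives
$$x_q\cdot\kappa_{-1}^{MU}(F_q)=m+C\cdot\emptyset_m(x_q),$$
and restricting to a point shows that $C=-1$. The right-hand side is then
$x_q\lambda_m(x_q)$. By \eqref{eq:ann}, the class $\kappa_{-1}^{MU}(F_q)$ differs from
$\lambda_m(x_q)$ by an integer multiple of $[\bP^1]\cdot\Ind_{\{e\}}^{G_q}(1)$.

The disjoint union of $|G|$ copies of $\Sigma$ has the same fixed-point data as the
disjoint union, over $[q]\in S/G$, of $|G|/m_q$ copies of $G\times_{G_q}F_q$. By
Lemma \ref{lem:diff} there are $c\in\bZ$ and $d\in\HH_2(G)$ such that
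$$|G|\cdot\kappa_{-1}^{MU}(\rho)=c[\bP^1]\cdot\Ind_{\{e\}}^G(1)
+\sum_{[q]}\tfrac{|G|}{m_q}\Ind_{G_q}^G\big(\lambda_{m_q}(x_q)\big)+N(d).$$
Restricting to a point gives $c=1-g-\frac{|G|}{2}\sum(1-\frac1{m_q})$. By the
Riemann--Hurwitz formula this is $|G|\big(1-h-\sum(1-\frac1{m_q})\big)$. As $|G|$
annihilates $\HH_2(G)$, this proves (i).

The first claim in (ii) is Lemma \ref{lem:diff}. For the second, let $k$ be large
enough that each $\alpha\in\HH_2(G)$ is represented by a map to $BG$ from a
connected surface of genus $k$. Let $\Sigma_\alpha$ be the equivariant connected sum,
along a free orbit, of $\Sigma$ with the associated principal $G$-bundle. It is
connected, has genus $g+k|G|$, and has the fixed-point data of $\Sigma$. For the pair
$(\Sigma_\alpha,\Sigma)$, the surface $D/G$ is the connected sum of the chosen surface
with a double, and the double bounds over $BG$. So $d=\alpha$, and
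$$\kappa_{-1}^{MU}(\Sigma_\alpha)=\kappa_{-1}^{MU}(\Sigma)
-k[\bP^1]\cdot\Ind_{\{e\}}^G(1)+N(\alpha).$$
These classes fill a coset of $\mathcal{B}$.
\end{proof}

\begin{rem}
The complex cobordism of a finite abelian group is torsion-free, so $\mathcal{B}$
restricts to zero on every abelian subgroup. The route to a general formula through
abelian subgroups, suggested before \cite[Corollary 4.5]{RW}, can therefore succeed
only up to torsion.
\end{rem}

\subsection{Distinguishing actions}

The following extends the power-sum argument of \cite[Corollary 4.3]{RW}.

\begin{lem}\label{lem:data}
Let $G$ be a $p$-group, and $\E$ be either $\K$ or a Morava $E$-theory at $p$. The
classes $\kappa_j^E(\rho)$ with $j\geq1$ determine the fixed-point data of $\rho$.
\end{lem}
\begin{proof}
Use periodicity to place all classes in degree $0$. Let $t\in G$ have order $m>1$,
let $L$ be the character of $A=\langle t\rangle$ with $L(t)=e^{2\pi i/m}$, and put
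$x=c_1^E(L)$. There is a ring homomorphism $\Phi$ from $\E^0(BA)$ to a field of
characteristic zero such that the elements $\Phi([b](x))$, for $b\in\bZ/m$, are
distinct. For $K$-theory, send $1-x$ to a primitive $m$th root of unity over
$\bQ_p$. For Morava $E$-theory, send $x$ to a point of exact order $m$ of the formal
group \cite[Section 6]{HKR}.

The class $[m/p](x)$ restricts to zero on each proper subgroup of $A$, so it
annihilates all transfers from proper subgroups. As $\Phi([m/p](x))\neq0$, the map
$\Phi$ kills these transfers. Applying \eqref{eq:kappaj} to $\rho|_A$ gives
$$\Phi\big(\kappa_j^E(\rho)|_A\big)=\sum_{b\in(\bZ/m)^\times}n_b(t)\cdot\Phi([b](x))^j
\qquad\text{for all }j\geq1,$$
where $n_b(t)$ counts the fixed points of $t$ with tangent representation
$L^{\otimes b}$. The $\Phi([b](x))$ appearing here are distinct and nonzero, so by the
Vandermonde determinant these sums determine the $n_b(t)$.

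For $q\in S$ let $r_q$ be the generator of $G_q$ which acts on $T_q\Sigma$ by
$e^{2\pi i/m_q}$, and let $\nu(r)$ be the number of $q$ with $r_q=r$. Then $n_1(t)$ is
the sum of $\nu(r)$ over those $r$ whose order is divisible by $m$ and which satisfy
$r^{|r|/m}=t$. The only such $r$ of order $m$ is $t$, so downwards induction on the
order determines the function $\nu$. Finally, an orbit in $S$, with its line bundle,
is determined up to isomorphism by the conjugacy class of $r_q$. The number of orbits
with $r_q$ conjugate to $r$ is $\nu(r)/[C_G(r):\langle r\rangle]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $G$ be a $p$-group. The Landweber--Novikov operations show that (i) implies (ii),
and (ii) implies (iii) by naturality. Assume (iii). The fixed-point data agree by
Lemma \ref{lem:data}, so Lemma \ref{lem:diff} applies, with $c=0$, and shows that
$N(d)$ vanishes in $\E^{-2}(BG)$. As $\HH_2(G)$ is a $p$-group, Theorem \ref{thm:norm}
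gives $\delta(\rho,\rho')=0$, which is (iv). Lemmas \ref{lem:diff} and \ref{lem:toral}
show that (iv) implies (v), and (v) implies (i) by bordism invariance.

If the $K$-theory classes agree then so do the fixed-point data, by Lemma
\ref{lem:data}. Conversely, if the fixed-point data agree then so do the $\kappa_i^K$
with $i\geq0$, by Section \ref{sec:surfaces}. The classes $\kappa_{-1}^K$ differ by
$N(d)$, which vanishes in $K$-theory by Theorem \ref{thm:norm}.

For general $G$ it remains to see that a class $z\in\MU^*(BG)$ which vanishes on each
Sylow subgroup $P$ is zero. Choose integers $a_P$ with $\sum a_P[G:P]=1$. Then
$w:=\sum a_P\Ind_P^G(1)$ restricts to $1$ on a point, so is a unit by completeness,
and $wz=\sum a_P\Ind_P^G(z|_P)=0$.
\end{proof}

\begin{rem}
For cyclic groups the fixed-point data determine the action up to conjugacy, by
Nielsen's classification, so Theorem \ref{thm:main} recovers the fact that
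$\kappa_{-1}^{MU}$ is a complete invariant for cyclic $p$-groups. In general,
bordism cannot be replaced by conjugacy. For example, take two free actions of
$C_p\times C_p$ on the same surface with different classes in
$\HH_2(C_p\times C_p)=\bZ/p$. They satisfy (iv) but are not conjugate.
\end{rem}

\section{An example with quotient of genus 3}\label{sec:example}

We describe a group of nilpotency class two, of the kind used by Bogomolov
\cite{Bogomolov}. It is chosen to have a symmetry which will be needed in the next
section.

Let $p$ be any prime and $V=\bF_{p^2}^3$, considered as a vector space over $\bF_p$.
Write $(-)^*$ for the conjugate transpose. Let $\mathfrak{u}$ be the space of
$3\times3$ matrices $A$ over $\bF_{p^2}$ with $A^*=-A$, and $W$ be its quotient by the
line of scalar matrices in it. Choose $\epsilon\in\bF_{p^2}$ with
$\epsilon+\bar\epsilon=1$, and make $G=W\times V$ into a group of order $p^{14}$ by
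$$(w,v)\cdot(w',v')=(w+w'+\epsilon\,v{v'}^*-\bar\epsilon\,v'v^*,\ v+v').$$
The commutator of these two elements is the image in $W$ of
$$c(v,v'):=v{v'}^*-v'v^*\in\mathfrak{u}.$$
Such matrices span $\mathfrak{u}$, so $W=[G,G]$. The map $c$ is alternating, so defines
a homomorphism
$$\bar c:\HH_2(G)\lra\HH_2(V)=\Lambda^2_{\bF_p}V\lra\mathfrak{u}.$$
If two elements commute then $c(v,v')$ is a scalar matrix of rank at most $2$, so it is
zero. Thus $\bar c$ vanishes on toral classes.

Choose $\tau\in\bF_{p^2}-\bF_p$. For the standard basis $e_1,e_2,e_3$ we have
$\sum_i c(e_i,\tau e_i)=(\bar\tau-\tau)I$. Hence $a_i\mapsto(0,e_i)$ and
$b_i\mapsto(0,\tau e_i)$ define a surjection from the fundamental group of a surface of
genus $3$ to $G$. Its class $\alpha\in\HH_2(G)$ has $\bar c(\alpha)\neq0$. We obtain a
free action $\rho$ on a surface of genus $1+2p^{14}$, for which
$$\kappa_{-1}^{MU}(\rho)=-2[\bP^1]\cdot\Ind_{\{e\}}^G(1)+N(\alpha).$$
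The first term is the one given by Theorem \ref{thm:formula} (i). The second is a
torsion class which is nonzero at each height $n\geq2$.

\begin{lem}\label{lem:orderp}
For this group, $\HH_2(G)$ contains a non-toral class of order $p$.
\end{lem}
\begin{proof}
The group $\mu=\{\zeta\in\bF_{p^2}:\zeta\bar\zeta=1\}$, of order $p+1$, acts on $G$ by
$(w,v)\mapsto(w,\zeta v)$, and $\bar c$ is invariant. So
$\alpha_0:=\sum_{\zeta}\zeta_*\alpha$ has $\bar c(\alpha_0)=\bar c(\alpha)\neq0$, and is
not toral. Ganea's exact sequence \cite{Ganea} for the central subgroup $W$ is
$$V\otimes W\lra\HH_2(G)\lra\HH_2(V).$$
It remains exact on taking $\mu$-invariants, and $(V\otimes W)^\mu=0$. Thus
$\HH_2(G)^\mu$ embeds in $\Lambda^2V$, and $p\alpha_0=0$.
\end{proof}

\section{The cohomology of $BG$ need not be even}\label{sec:odd}

Kriz \cite{Kriz} and Kriz--Lee \cite{KrizLee} showed that for odd $p$ the Sylow
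$p$-subgroup of $GL_4(\bF_p)$, of order $p^6$, has Morava $K$-theory in odd degrees at
all heights $n\geq2$. The torsion that we have found in $\kappa_{-1}$ gives a general
source of such groups.

\begin{cor}\label{cor:morava}
If $p$ divides the order of $\Bog(G)$, then $K(n)^{\mathrm{odd}}(BG)\neq0$ at the prime
$p$ for every $n\geq2$.
\end{cor}
\begin{proof}
If $K(n)^*(BG)$ is concentrated in even degrees, then the Morava $E$-cohomology of $BG$
at height $n$ is a finitely generated free module \cite[Section 8]{HSt}. But it contains
$p$-torsion by Theorem \ref{thm:norm}.
\end{proof}

There are groups with nonzero Bogomolov multiplier of order $p^5$ for every odd $p$
\cite{HKK}, and of order $64$ \cite{CHKK}. We know of no earlier example of odd Morava
$K$-theory of a finite group at the prime $2$. The order $64$ is the least possible
there, by Schuster's calculation for the groups of order $32$ \cite{Schuster}.

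Kono and Yagita \cite{KY} conjectured that the Brown--Peterson cohomology of the
classifying space of a compact Lie group vanishes in odd degrees. S.~Kriz \cite{SKriz}
has disproved the evenness conjecture for homotopical equivariant bordism, and
Samperton--Segovia \cite{SS} ask whether the geometric groups $\Omega_*^{U,G}$ can be
nonzero in odd degrees. By Lemma \ref{lem:orderp}, the following disproves the
conjecture of Kono--Yagita at every prime and answers this question.

\begin{thm}
If $\HH_2(G)$ contains a non-toral class of order $p$, then the norm map
$$N:\MU_5(B(G\times G))\lra\MU^{-5}(B(G\times G))$$
is nonzero. Moreover $\BP^{\mathrm{odd}}(B(G\times G))\neq0$ at the prime $p$, and
$\Omega_5^{U,G\times G}\neq0$.
\end{thm}
\begin{proof}
Extend the given class to a map $M\to\MU\wedge BG_+$ from the Moore spectrum
$M=S^2\cup_pe^3$. Squaring this and multiplying gives a map
$$\MU\wedge M\wedge M\lra\MU\wedge B(G\times G)_+.$$
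The spectrum $M\wedge M$ has cells in dimensions $4$, $5$ and $6$, so the generator of
$\HH_5(M\wedge M)=\Tor(\bZ/p,\bZ/p)$ lifts to $\MU_5(M\wedge M)$. Let
$\gamma\in\MU_5(B(G\times G))$ be the image of such a lift.

Take $\phi$ and $X$ from Proposition \ref{prop:finite}, and form
$$\phi\times\phi:\Sigma^\infty B(G\times G)_+\lra\MU\wedge(X\times X)_+.$$
The map $\bZ/p=\HH_2(M)\to\HH_2(X)$ induced by $\phi$ is injective. As $\Tor$ is left
exact, so is the map $\Tor(\bZ/p,\bZ/p)\to\Tor(\HH_2(X),\HH_2(X))$. By naturality of the
K\"unneth sequence, the image of $(\phi\times\phi)_*(\gamma)$ in $\HH_5(X\times X)$ is
nonzero, of order $p$. It therefore remains nonzero in $\HH_5(X\times X;\bZ/p^k)$ for
some $k$.

Choose $n$ with $2p^n-2>2\dim X+6$. Let $\mathrm{t}$ be the quotient $\MU_{(p)}$-module
with homotopy $\bZ/p^k[v_n]$ obtained by killing $p^k$ and the other polynomial
generators, and put $\T=v_n^{-1}\mathrm{t}$. This is a finite extension of copies of
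$K(n)$, so is $K(n)$-local. By the choice of $n$, both maps
$$\HH_5(X\times X;\bZ/p^k)\longleftarrow\mathrm{t}_5(X\times X)\lra\T_5(X\times X)$$
are isomorphisms. So $(\phi\times\phi)_*(\gamma)$ is nonzero in $\T_5(X\times X)$. By
Lemma \ref{lem:factor}, applied to $G\times G$, the class $N(\gamma)$ is nonzero in
$\T^{-5}(B(G\times G))$.

It is then nonzero in the cohomology theories $\MU$ and $\MU_{(p)}$, and the latter is a
product of even suspensions of $\BP$. Finally, $N$ factors through $\iota$, so
$\iota(\gamma)\neq0\in\Omega_5^{U,G\times G}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} M.~Abouzaid and S.~Bai, \emph{Bordism and resolution of singularities},
arXiv:2412.04451.

\bibitem{AH} D.~W. Anderson and L.~Hodgkin, \emph{The $K$-theory of Eilenberg--MacLane
complexes}, Topology \textbf{7} (1968).

\bibitem{ASSU} A.~Angel, E.~Samperton, C.~Segovia and B.~Uribe, \emph{Oriented and unitary
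equivariant bordism of surfaces}, Algebr. Geom. Topol. \textbf{24} (2024);
arXiv:2111.02693.

\bibitem{Atiyah} M.~F. Atiyah, \emph{Characters and cohomology of finite groups}, Publ.
Math. IH\'ES \textbf{9} (1961).

\bibitem{BM} E.~Bierstone and P.~D. Milman, \emph{Canonical desingularization in
characteristic zero by blowing up the maximum strata of a local invariant}, Invent. Math.
\textbf{128} (1997).

\bibitem{Bogomolov} F.~A. Bogomolov, \emph{The Brauer group of quotient spaces by linear
group actions}, Math. USSR-Izv. \textbf{30} (1988).

\bibitem{CHKK} H.~Chu, S.-J. Hu, M.~Kang and B.~Kunyavskii, \emph{Noether's problem and the
unramified Brauer group for groups of order 64}, Int. Math. Res. Not. (2010).

\bibitem{CM} D.~Clausen and A.~Mathew, \emph{A short proof of telescopic Tate vanishing},
Proc. Amer. Math. Soc. \textbf{145} (2017).

\bibitem{CTS} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, \emph{The rationality problem for
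fields of invariants under linear algebraic groups (with special regards to the Brauer
group)}, Algebraic groups and homogeneous spaces, Tata Inst. Fund. Res., 2007.

\bibitem{tomDieck} T.~tom Dieck, \emph{Bordism of $G$-manifolds and integrality theorems},
Topology \textbf{9} (1970).

\bibitem{EKMM} A.~D. Elmendorf, I.~Kriz, M.~A. Mandell and J.~P. May, \emph{Rings, modules,
and algebras in stable homotopy theory}, Amer. Math. Soc., 1997.

\bibitem{Ganea} T.~Ganea, \emph{Homologie et extensions centrales de groupes}, C. R. Acad.
Sci. Paris \textbf{266} (1968).

\bibitem{GM} J.~P.~C. Greenlees and J.~P. May, \emph{Generalized Tate cohomology}, Mem.
Amer. Math. Soc. \textbf{113} (1995).

\bibitem{GS} J.~P.~C. Greenlees and H.~Sadofsky, \emph{The Tate spectrum of $v_n$-periodic
complex oriented theories}, Math. Z. \textbf{222} (1996).

\bibitem{HKR} M.~J. Hopkins, N.~J. Kuhn and D.~C. Ravenel, \emph{Generalized group
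characters and complex oriented cohomology theories}, J. Amer. Math. Soc. \textbf{13}
(2000).

\bibitem{HKK} A.~Hoshi, M.~Kang and B.~Kunyavskii, \emph{Noether's problem and unramified
Brauer groups}, Asian J. Math. \textbf{17} (2013).

\bibitem{HS} M.~Hovey and H.~Sadofsky, \emph{Tate cohomology lowers chromatic Bousfield
classes}, Proc. Amer. Math. Soc. \textbf{124} (1996).

\bibitem{HSt} M.~Hovey and N.~P. Strickland, \emph{Morava $K$-theories and localisation},
Mem. Amer. Math. Soc. \textbf{139} (1999).

\bibitem{JW} D.~C. Johnson and W.~S. Wilson, \emph{The Brown--Peterson homology of
elementary $p$-groups}, Amer. J. Math. \textbf{107} (1985).

\bibitem{KU} N.~Kawazumi and T.~Uemura, \emph{Riemann--Hurwitz formula for Morita--Mumford
classes and surface symmetries}, Kodai Math. J. \textbf{21} (1998).

\bibitem{KY} A.~Kono and N.~Yagita, \emph{Brown--Peterson and ordinary and Morava
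$K$-theories of the classifying spaces of compact Lie groups}, Trans. Amer. Math. Soc.
\textbf{339} (1993).

\bibitem{Kriz} I.~Kriz, \emph{Morava $K$-theory of classifying spaces: some calculations},
Topology \textbf{36} (1997).

\bibitem{KrizLee} I.~Kriz and K.~P. Lee, \emph{Odd-degree elements in the Morava $K(n)$
cohomology of finite groups}, Topology Appl. \textbf{103} (2000).

\bibitem{SKriz} S.~Kriz, \emph{On completion and the evenness conjecture for homotopical
equivariant cobordism}, preprint.

\bibitem{Landweber} P.~S. Landweber, \emph{Homological properties of comodules over
$MU_*(MU)$ and $BP_*(BP)$}, Amer. J. Math. \textbf{98} (1976).

\bibitem{RW} O.~Randal-Williams, \emph{Mumford--Morita--Miller classes in generalised
cohomology theories}, arXiv:2610.01888.

\bibitem{Ravenel} D.~C. Ravenel, \emph{Localization with respect to certain periodic
homology theories}, Amer. J. Math. \textbf{106} (1984).

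\bibitem{RavWil} D.~C. Ravenel and W.~S. Wilson, \emph{The Morava $K$-theories of
Eilenberg--MacLane spaces and the Conner--Floyd conjecture}, Amer. J. Math. \textbf{102}
(1980).

\bibitem{Samperton} E.~Samperton, \emph{Free actions on surfaces that do not extend to
arbitrary actions on 3-manifolds}, arXiv:2107.06982.

\bibitem{SS} E.~Samperton and C.~Segovia, \emph{Topological perspectives on the vanishing of
some Bogomolov multipliers}, arXiv:2608.14897.

\bibitem{Schuster} B.~Schuster, \emph{Morava $K$-theory of groups of order 32}, Algebr.
Geom. Topol. \textbf{11} (2011).

\bibitem{Wilson} W.~S. Wilson, \emph{The $\Omega$-spectrum for Brown--Peterson cohomology.
Part II}, Amer. J. Math. \textbf{97} (1975).

\end{thebibliography}

\end{document}
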